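\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lem]{Remark}
\newtheorem{ex}{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The Rational Isolated $j$-Invariants of $X_1(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

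\begin{document}

\begin{abstract}
We determine all rational $j$-invariants of isolated points on the modular curves $X_1(N)$. There are exactly 17: the 13 CM values and four others. This proves a conjecture of Bourdon, Hashimoto, Keller, Klagsbrun, Lowry-Duda, Morrison, Najman, and Shukla, and it answers the finiteness question of Bourdon, Ejder, Liu, Odumodu, and Viray over $\Q$. We do not assume a positive answer to Serre's Uniformity problem. Instead we show that the division fields of a counterexample could not be entangled enough to produce a point of low degree.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve with a point of order $N$ over a number field gives a closed point on the modular curve $X_1(N)$. Most closed points of a given degree move in a family parameterized by $\PP^1$ or by an abelian variety of positive rank. The others are called \textbf{isolated} \cite{BELOV}. They include every \textbf{sporadic} point, that is, every $x$ such that only finitely many points have degree at most $\deg(x)$. Isolated points are the main obstacle to classifying torsion subgroups in a fixed degree.

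Every CM $j$-invariant is the image of a sporadic point on some $X_1(N)$ \cite[Theorem 7.1]{BELOV}. Bourdon, Ejder, Liu, Odumodu, and Viray asked whether only finitely many $j$-invariants of bounded degree come from isolated points. For $j\in\Q$ they showed that this would follow from a positive answer to Serre's Uniformity problem. After an extensive computation, Bourdon, Hashimoto, Keller, Klagsbrun, Lowry-Duda, Morrison, Najman, and Shukla proposed a complete list \cite[Conjecture 4]{BHK}. We prove their conjecture.

\begin{thm}\label{main}
A rational number $j$ is the $j$-invariant of an isolated point on $X_1(N)$ for some $N\in\Z^+$ if and only if $j$ is one of the 13 rational CM $j$-invariants or
\[
j\in\left\{-\frac{140625}{8},\ \ \frac{351}{4},\ \ -7\cdot 11^3,\ \ -7\cdot137^3\cdot2083^3\right\}.
\]
\end{thm}

\begin{ex}\label{four}
The four non-CM values are known to occur. In order, they come from isolated points of degree 3 on $X_1(21)$ \cite{Najman}, degree 9 on $X_1(28)$ \cite{BGRW}, degree 6 on $X_1(37)$ \cite{vH}, and degree 18 on $X_1(37)$ (see the appendix to \cite{BHK} by Derickx and van Hoeij).
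\end{ex}

\begin{cor}
Let $x\in X_1(N)$ be a closed point whose $j$-invariant is rational and is not one of these 17 numbers. Then $X_1(N)$ has infinitely many points of degree $\deg(x)$. In particular, $x$ is not sporadic.
\end{cor}

The corollary follows from the theorem by \cite[Theorem 4.2]{BELOV}. The harder case of the theorem is that of curves without a rational isogeny. Such a curve might have mod $p$ image in the normalizer of a non-split Cartan subgroup for arbitrarily many primes $p$. Each of these normalizers acts transitively on points of order $p$, but entanglement among the division fields could still break the points of order $N$ into many small orbits. We show that this does not happen.

\begin{thm}\label{uniform}
Let $E/\Q$ be a non-CM elliptic curve with no rational isogeny of prime degree, and suppose $j(E)$ is not in the finite list \cite[Table 1]{MR}. Then for every $N$ and every closed point $x\in X_1(N)$ with $j(x)=j(E)$,
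\[
\deg(x)\ \geq\ \frac{1}{12}\deg\big(X_1(N)\to X(1)\big)\ >\ \frac{N^2}{4\pi^2}.
\]
\end{thm}

The middle quantity exceeds the genus of $X_1(N)$, so these points are not isolated.

\begin{remark}
Our results do not settle Serre's Uniformity problem. A counterexample at a large prime $p$ would give a sporadic point on $X_1(p^2)$ \cite{BN}, but that point comes from a geometrically isogenous curve whose $j$-invariant is not rational.
\end{remark}

\subsection{General Approach.} Closed points above $j(E)$ correspond to Galois orbits of points of order $N$, and an isolated point requires an orbit of density less than $1/12$. For a curve without an isogeny, local arguments show that such an orbit forces several independent quadratic or cubic relations among division fields. There are then two cases.

If $j(E)\in\Z$, we average the N\'eron local height against the Fourier transform of one orbit. This bounds $|j(E)|$ by a small power of the level (Proposition \ref{integral}). But each large prime in a relation divides $j(E)$ or $j(E)-1728$ at least three times, and this gives a contradiction.

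If a prime $q$ divides the denominator of $j(E)$, then a relation gives a map to a modular abelian variety of rank zero. The derivative of this map at the cusp is an exponential sum which may well vanish modulo $q$, so we cannot expect a formal immersion. We choose a relation which avoids the \emph{largest} non-split Cartan prime. That prime puts $E$ so close to the cusp, $q$-adically, that the exponential sum would be divisible by a power of $q$ exceeding its norm.

For a curve with an isogeny we reduce to a few levels $N$ for which $J_1(N)(\Q)$ is finite. At such a level, a point which is $q$-adically near the cusps is linearly equivalent to a cuspidal divisor (Proposition \ref{cusp}). What remains are elementary Diophantine equations.

\subsection{Other Related Work.} Theorem \ref{main} was known for points of odd degree \cite{BGRW}, for prime-power $N$ \cite{BE}, and for curves of small conductor \cite{BHK}. We use all three results. Terao \cite{Terao} derived the full statement from a conjecture of Zywina which includes both Serre uniformity and the determination of rational points on many curves of high genus. Bourdon \cite{Bourdon} relates the finiteness question to other uniformity problems. Points of low degree coming from an entire geometric isogeny class are studied by Bourdon and Najman \cite{BN} and by Bourdon, Ryalls, and Watson \cite{BRW}, whose paper was our starting point.

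The use of rank zero quotients near a cusp is due to Mazur \cite{Mazur78}. It was adapted to Cartan level structures by Darmon and Merel \cite{DM} and Lemos \cite{Lemos}. Proposition \ref{integral} is a form of Runge's method as used by Bilu, Parent, and Rebolledo \cite{BPR}, and its proof follows the Fourier averaging of Elkies and of Hindry and Silverman \cite{HS}. The use of canonical subgroups in Lemma \ref{local} follows Furio and Lombardo \cite{FL}.

\subsection{Computations.} This paper requires no new machine computation. It does depend on computer-assisted results of other authors, notably those of Mayle and Rouse \cite{MR}, and we state these in Section 2. Elliptic curves are named by Cremona label, and their ranks are taken from \cite{Cremona}.

\section{Background and Notation}

\subsection{Conventions.} Throughout, $E/\Q$ is a non-CM elliptic curve with $j$-invariant $j$ and discriminant $\Delta$. We write $a\sim b$ if $a/b$ is a rational square; thus $\Delta\sim j-1728$. Subgroups of $\GL_2(\F_\ell)$ have their usual labels: $\ell$B is a Borel subgroup, $\ell$Cs is a split Cartan subgroup, $\ell$Ns and $\ell$Nn are the normalizers of split and non-split Cartan subgroups, and $\ell$S4 has projective image $S_4$. We use the standard coordinate $t_n$ on $X_0(n)$, so that
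\[
j=\frac{(t_2+16)^3}{t_2}=\frac{(t_3+27)(t_3+3)^3}{t_3}=\frac{(t_5^2+10t_5+5)^3}{t_5},\qquad t_3=(t_9+3)^3-27 .
\]
A \textbf{transvection} is a $\GL_2(\Z_2)$-conjugate of $\mat1101$, and $\Gamma(2^k)$ denotes the principal congruence subgroup of $\SL_2(\Z_2)$. For $k\ge2$, it is topologically generated by the $2^k$-th powers of transvections.

\subsection{Orbits and Isolated Points.}\label{orbits} Let $G\subseteq \GL_2(\widehat\Z)$ be generated by $-I$ and the image of the adelic Galois representation of $E$. This group is unchanged by quadratic twists, and we may assume it equals the image. Write $G_\ell$ for its $\ell$-adic projection and $G(n)$ for its reduction mod $n$. Let $V(n)$ and $V_\ell$ be the sets of primitive vectors in $(\Z/n\Z)^2$ and $\Z_\ell^2$.

A closed point $x\in X_1(N)$ above $j$ corresponds to a $G$-orbit $O\subseteq V(N)$. Its \textbf{density} is
\[
\delta=\#O/\#V(N)=\deg(x)/\deg(X_1(N)\to X(1)).
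\]
If $x$ is isolated then $h^0(x)=1$. So $\deg(x)$ is at most the genus, and $\delta<1/12$. If moreover $O$ is the full preimage of an orbit in $V(N')$, then the image of $x$ on $X_1(N')$ is isolated \cite[Theorem 4.3]{BELOV}.

We will often replace $G$ by its projection to $\prod_{\ell\in S}\GL_2(\Z_\ell)$ for a set $S$ of primes. We let $\Gamma_\ell\trianglelefteq G_\ell$ be the subgroup of this projection which is trivial at all other primes of $S$. If $\Gamma_\ell$ is transitive on $V_\ell$, then every orbit is a product with $V_\ell$, and we may \textbf{discard} $\ell$ from $S$. By Goursat's lemma and the Jordan--H\"older theorem:
\begin{equation}\label{goursat}
\text{every chief factor of $G_\ell/\Gamma_\ell$ is $G$-isomorphic to a chief factor of some other $G_{\ell'}$.}
\end{equation}
Non-surjective mod $\ell$ images over $\Q$ are solvable. Thus if $\ell\geq5$ and $G(\ell)=\GL_2(\F_\ell)$, then $\Gamma_\ell\supseteq\SL_2(\Z_\ell)$. We discard all such primes.

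Let $\cK$ be the set of $j$-invariants of elliptic curves over $\Q$ whose conductor is at most $500000$ or has no prime factor greater than 7.

\begin{thm}[\cite{BHK,BGRW,BE}]\label{known}
Let $x\in X_1(N)$ be a non-CM isolated point with $j(x)\in\Q$. If $j(x)\in\cK$, or $\deg(x)$ is odd, or $N$ is a prime power, then $j(x)$ is one of the four values in Theorem \ref{main}.
\end{thm}

\subsection{Galois Representations.} We collect the parts of the classification of $\ell$-adic images that we need.

\begin{thm}\label{images}\leavevmode
\begin{enumerate}
\item \cite{Mazur78,BPR,BDMTV1,BDMTV2,FL} Let $\ell\geq5$. If $G(\ell)$ is irreducible and not $\GL_2(\F_\ell)$, then it is $5\mathrm{S4}$ or $13\mathrm{S4}$, or lies in $5\mathrm{Ns}$ or $7\mathrm{Ns}$, or equals $\ell\mathrm{Nn}$ with $\ell\neq13$.
\item \cite{Greenberg,GRSS} If $\ell\geq5$ and $G(\ell)$ is reducible, then $G_\ell$ has level $\ell$, unless $\ell=5$ and $E$ is $\Q$-isogenous to a curve with image in $5\mathrm{Cs}$.
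\item \cite{SZ,RSZB} If $G(3)$ is reducible, then $G_3$ is the full preimage of $3\mathrm B$, or $G(3)\subseteq3\mathrm{Cs}$, or $E$ has a rational cyclic $9$-isogeny, or $t_3$ is a cube. The level of $G_3$ divides $9$ unless $E$ has a cyclic $9$-isogeny with $t_9$ a cube.
\item \cite{SZ,RSZB} If $G(3)=\GL_2(\F_3)$, then $G_3$ is $\GL_2(\Z_3)$ or Elkies's group $9\mathrm{XE}$. The latter has level $9$, is transitive on $V_3$, and modulo $9$ is an extension of $\GL_2(\F_3)$ by scalars. Its $j$-map is
\[
3^7(t^2-1)^3(t^6+3t^5+6t^4+t^3-3t^2+12t+16)^3(2t^3+3t^2-3t-5)/(t^3-3t-1)^9 .
\]
\item \cite{RSZB,BBHJM,FL7,APZB} Let $\ell\in\{3,5,7,13\}$. Suppose $G(\ell)$ is irreducible and is neither $\GL_2(\F_3)$ nor $5\mathrm{Nn}$. Then $\mathfrak g=\{A:I+\ell A\in G(\ell^2)\}$ is a field $\F_{\ell^2}$ or has dimension at least $3$. It is all of $M_2(\F_\ell)$ if $\ell\geq7$ or $G(\ell)=5\mathrm{S4}$. If $\mathfrak g=\F_9$, then $G_3$ is the full preimage $9\mathrm{Nn}$ of the normalizer of a non-split Cartan subgroup mod $9$.
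\item \cite{RZB} The $2$-adic image of every non-CM curve over $\Q$ has level dividing $32$. If $G_2$ has level $32$, then the isogeny class of $E$ contains a cyclic $4$-isogeny, or $j$ is one of the eight exceptional values of \cite{RZB}, none of which is a cube. If $G(8)$ normalizes a non-split Cartan subgroup, then $G_2$ is the full preimage of such a normalizer mod $8$ or mod $16$.
\item \cite{Chiloyan} If $E$ has a rational cyclic $10$-isogeny, then $[\GL_2(\Z_2):G_2]\leq6$.
\end{enumerate}
\end{thm}

In (4), the formula gives $\ord_3(j)\geq4$. So $\ord_3(\Delta)$ is odd if $G_3=9\mathrm{XE}$. In (5), we have $\mathfrak gv=\F_\ell^2$ for all $v\neq0$. Indeed, in dimension 3 the space $\mathfrak g$ would otherwise be the orthogonal complement of a rank one matrix, whose image would be $G$-stable. Hence in (5) the kernel of $G_\ell\to G(\ell)$ is transitive on the fibers of $V_\ell\to V(\ell)$.

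We have $G(3)\subseteq 3\mathrm{Nn}$ if and only if $j=\gamma^3$ with $\gamma\in\Q$. The group $3\mathrm{Nn}$ is semidihedral of order 16. Its subgroups of index 2 are $Q_8$, $3\mathrm{Ns}$, and the Cartan subgroup. Their fixed fields are generated by square roots of $-3$, $d$, and $-3d$, where $d=\gamma^2+12\gamma+144$. Of the three, only $3\mathrm{Ns}$ is intransitive on $V(3)$.

\subsection{Modular Curves.} Let $\cM$ be the finite set of $j$-invariants in \cite[Table 1]{MR}. It contains all non-CM values from $X_0(n)(\Q)$ for $n\in\{11,15,17,21,37\}$, and the one value for which $G(7)$ is a proper subgroup of $7\mathrm{Ns}$.

\begin{thm}\label{curves}\leavevmode
\begin{enumerate}
\item \textup{(Mayle, Rouse \cite[Theorem 1]{MR})} Let $H\supseteq G$ have level at most $70$ and not equal to $46$, $55$, $57$, $58$, $62$, or $69$. If $X_H$ maps onto an elliptic curve of rank $0$ over $\Q$, then $j\in\cM$.
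\item \textup{(Lemos \cite{Lemos}; Daniels, Rouse \cite[Theorem 6.2]{DR}; see \cite[\S2]{MR})} If $G(p)=p\mathrm{Nn}$ for some $p\geq5$, then $E$ has no rational isogeny, and $G(q)\not\subseteq q\mathrm{Ns}$ for every odd prime $q$.
\item \textup{(Daniels, Gonz\'alez-Jim\'enez \cite{DGJ})} The fiber products of $X_{5\mathrm{S4}}$ with $X_0(2)$ or $X_0(7)$, of $X_{3\mathrm{Nn}}$ with $X_0(7)$ or $X_0(13)$, and of the curve $\Delta\sim1$ with $X_0(5)$ or $X_0(13)$ have genus at most $2$ and no non-cuspidal non-CM rational points.
\item \textup{(Vukorepa \cite{Vukorepa})} $E$ has no cyclic $91$-isogeny over a quadratic field.
\item \textup{(\cite[Theorem 3.1]{DEHMZ})} The group $J_1(N)(\Q)$ is finite if $N$ divides $40$, $52$, $72$, or $96$.
\end{enumerate}
\end{thm}

To apply (1), recall that an elliptic curve $A/\Q$ is an isogeny factor of the Jacobian of $X_H$ if $H$ fixes a nonzero vector in the automorphic representation $\pi_A$; see \cite[Appendix A]{RSZB}.

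\begin{lem}\label{table}
No $j\in\cM$ other than the four values in Theorem \ref{main} comes from an isolated point.
\end{lem}

\begin{proof}
Factoring the discriminants of the models in \cite[Table 1]{MR} shows that all entries lie in $\cK$, except possibly
\[
2^{15}7^5,\qquad -2^{-10}3^35^411^317^3,\qquad -2^23^75^3439^3 .
\]
The table gives their adelic indices as 84, 240, and 216. They lie on $X_{7\mathrm{Nn}}$, on $X_{\rm ns}^+(4)\times X_{5\mathrm{Ns}}$, and on $X_{9\mathrm{XE}}$. These three groups have indices 21, 60, and 27, and their orbits have density at least $1$, $1/3$, and $1$. So $\delta\geq1/4$, $1/12$, and $1/8$, respectively.
\end{proof}

\section{Preliminary Results}

In $\S\ref{sec:excl}$ and $\S\ref{sec:23}$ we assume $j\notin\cM$ and restrict the behavior of $G$ at small primes. In $\S\ref{sec:cusp}$ we study primes in the denominator of $j$, and in $\S\ref{sec:int}$ we treat integral $j$.

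\subsection{Excluded Images.}\label{sec:excl} Call a nonzero function on $\PP^1(\Z/M\Z)$ \textbf{primitive of level $M$} if, for every prime $\ell\mid M$, its sum over each fiber of the map to $\PP^1(\Z/(M/\ell)\Z)$ is zero. A product of primitive functions of coprime levels is primitive. If $G$ is intransitive on $\PP^1(\F_\ell)$, then it fixes a primitive function of level $\ell$.

\begin{prop}\label{excl}
None of the following holds.
\begin{enumerate}
\item $G$ fixes a primitive function of level $14$, $15$, $21$, $35$, $45$, $63$, or $70$.
\item $E$ gives a point on $X^+_{\rm ns}(4)$, and $G(q)$ lies in $q\mathrm B$ or $q\mathrm{Ns}$ for some $q\in\{3,5,7\}$.
\item $G(5)\subseteq5\mathrm{S4}$, and $E$ has image in $3\mathrm B$, $3\mathrm{Ns}$, or $13\mathrm B$.
\item $j$ is a cube and $G(5)\subseteq5\mathrm{Cs}$.
\item $\Delta\sim1,-1,-2,-3$, or $5$, and either $j$ is a cube or $E$ has a rational cyclic $9$-isogeny.
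\item $t_2$ is a cube and $t_2+64\sim1$.
\item $E$ has a rational $2$-torsion point, and one of $t_3,t_5,t_9$ is a rational cube.
\item $t_2\sim\pm1$ or $\pm2$, and $G(3)$ lies in $3\mathrm B$ or $3\mathrm{Ns}$.
\item $E$ has a rational $5$-isogeny, $j=\gamma^3$, and $\gamma-12\sim-3$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we exhibit an elliptic quotient of rank 0 and apply Theorem \ref{curves}(1).

(1) The primitive functions of level $M$ span an irreducible representation of $\GL_2(\Z/M\Z)$. It occurs in $\pi_A$ whenever the conductor of $A$ divides $M$ \cite{Casselman}. Take $A=$ 14a, 15a, 21a, or 35a.

(2), (3) The curves $X^+_{\rm ns}(4)\times X_0(q)$ and $X_{5\mathrm{S4}}\times X_0(3)$ have such quotients: they appear in \cite[Table 1]{MR} as 12.16.1.a.1, 20.24.1.g.1, 28.32.2.a.1, and 15.20.1.a.1. Both constituents of $\C[\PP^1(\F_q)]$ have a vector fixed by $q\mathrm{Ns}$, so we may replace $q\mathrm B$ by $q\mathrm{Ns}$. For $13\mathrm B$, note that $\PGL_2(\F_5)$ has two cuspidal representations. They are quadratic twists of each other, and one has a vector fixed by $S_4$. They are the types at 5 of the twists 325d and 325e, and both curves have rank 0.

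(4) The curve 225b has rank 0. Its type at 3 is the cuspidal representation of $\PGL_2(\F_3)$, which has a vector fixed by $3\mathrm{Nn}$. At 5, the preimage of $5\mathrm{Cs}$ is conjugate in $\GL_2(\Q_5)$ to the group defining $X_0(25)$.

(5), (6) The curves $y^2=c(\gamma^3-1728)$ and $y^2=c((t_9+3)^3-27)$ are isogenous to $y^2=x^3+c^3$. This has rank 0 for the five values of $c$ listed. Condition (6) gives $y^2=x^3+64$, which is the case $c=1$.

(7) On $X_0(6)$, $X_0(10)$, and $X_0(18)$, the functions $t_3$, $t_5$, and $t_9$ equal $h(h+n)^2/(h+n-1)$ with $n=9$, $5$, and $3$. Adjoining a cube root gives the curve $Y^2=X^6-(4n-2)X^3+1$. A quotient by $X\mapsto1/X$ is $y^2+3xy+ny=x^3$, which lies in the class 54a, 90a, or 162c.

(8) On $X_0(6)$ we have $t_2\sim h(h+8)(h+9)$. If $t_2=64r^3$, then $d\sim r^2-r+1$. So we obtain a point on $y^2=ch(h+8)(h+9)$ or $y^2=cr(r^2-r+1)$, with $c\in\{\pm1,\pm2\}$. These curves lie in the classes 24a, 48a, 192c, and 192d.

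(9) Here $t_5=s^3$ and $\gamma-12=(s^2+s-1)^2(s^2-2s+5)/s$. The curve $y^2=-3s(s^2-2s+5)$ lies in the class 180a.
\end{proof}

\subsection{The Primes 2 and 3.}\label{sec:23} Suppose $E$ has no rational point of order 2. Choose $\omega\in G_2$ of order 3, put $R=\Z_2[\omega]$, and identify $\Z_2^2$ with $R$. Then $M_2(\Z_2)=R\oplus Rs$, where $s$ is conjugation. Let $k\geq1$ be maximal such that $G(2^k)$ lies in the reduction of $R^\times\rtimes\langle s\rangle$. By \cite{DD}, we have $k\geq2$ if and only if
\begin{equation}\label{ns4}
j=-4a^3(a+8)\ \text{ for some }a\in\Q,\qquad\text{and then }\ \Delta\sim-((a-2)^2+8)<0 .
\end{equation}

\begin{lem}\label{two}
Suppose $E$ has no rational point of order $2$.
\begin{enumerate}
\item If $G_2/\Gamma_2$ has no chief factor of order $4$, then each fiber of $V_2\to V(2^k)$ lies in one $\Gamma_2$-orbit.
\item If $\Delta\not\sim\pm1,\pm2$, then $G_2\supseteq R^\times\rtimes\langle s\rangle$. Every character of $G_2$ is then a character of the determinant, possibly multiplied by the character of $\Q(\sqrt\Delta)$.
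\item $G_2$ is transitive on $V_2$, unless $k=2$ and $\Delta\sim-1$. In that case it has two orbits of density $1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $D=G_2\cap(R^\times\rtimes\langle s\rangle)$, the normalizer of $\langle\omega\rangle$, and let $P$ be the kernel of $G_2\to G(2^k)$. The Frattini argument gives $G_2=DP$. So $P$ contains some $I+2^k(\alpha+\beta s)$ with $\beta\in R^\times$. Hence $[\omega,P]$ contains $I+2^kRs$ modulo $2^{k+1}$. Squaring repeatedly, it contains $I+2^n\beta s$ modulo $2^{n+1}$ for all $\beta\in R^\times$ and $n>k$; when $k=1$, replace $\beta s$ by $\beta s+1$. In either case these matrices, applied to a primitive vector, span $R/2R$. So $[\omega,P]$ is transitive on the fibers. Under the hypothesis, $\omega$ centralizes the image of $P$ in $G_2/\Gamma_2$, so $[\omega,P]\subseteq\Gamma_2$.

(2) By the Frattini argument, $D$ surjects onto every pro-2 quotient of $G_2$, including the Galois group of $\Q(\zeta_8,\sqrt\Delta)$. The pro-2 group $(R^\times\rtimes\langle s\rangle)/\langle\omega\rangle$ has abelianization $\Z_2^\times\times\Z/2\Z$, so its Frattini quotient has order 8. Thus $D=R^\times\rtimes\langle s\rangle$, and both claims follow.

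(3) The case $k=1$ follows from the proof of (1), and $k\geq3$ from Theorem \ref{images}(6). If $k=2$, the group generated by $-\omega$ and $[\omega,P]$ has two orbits, distinguished by the norm mod 4. The group $G_2$ permutes them through the character of $\Q(\sqrt{-\Delta})$.
\end{proof}

\begin{lem}\label{three}
If $G(3)=\GL_2(\F_3)$, then $\Gamma_3$ contains $Q_8$ modulo $3$. If $G_3=\GL_2(\Z_3)$, then $3$ may be discarded.
\end{lem}

\begin{proof}
Suppose the first claim fails. Then $G_3/\Gamma_3$ surjects onto $\PGL_2(\F_3)=S_4$. A chief factor of order 4 with sign character that of $\Q(\sqrt{-3})$ can occur at no other prime than 2. So $G\to S_4$ factors through $G_2$. In particular, $\Q(E[2])=\Q(\zeta_3,\Delta^{1/3})$ and $\Delta\sim-3$.

If $k=1$, then $G_2=\GL_2(\Z_2)$. The map to $S_4$ then sends transvections to 4-cycles and factors through level 4. So $E$ gives a point on the level 12 curve on which the two $S_4$-extensions agree. If $k\geq2$, then $E$ gives a point on the fiber product of $X^+_{\rm ns}(4)$ with the level 6 curve on which the two $S_3$-extensions agree.

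Each of these curves has index 24, two cusps, no elliptic point of order 2, and three of order 3. So it has genus 1. Having level 12, it is an elliptic curve of conductor dividing 144, and all such curves have rank 0. This contradicts $j\notin\cM$.

For the second claim, \eqref{goursat} shows that $\Gamma_3$ also covers each chief factor $\mathfrak{sl}_2(\F_3)$ of $G_3$.
\end{proof}

\begin{lem}\label{six}
Suppose $E$ has a rational point of order $2$, that its isogeny class contains no cyclic $4$-isogeny, and that $t_2\not\sim\pm1,\pm2$. Then $G_2$ contains the fourth power of every transvection.
\end{lem}

\begin{proof}
The map $X_{G_2}\to X_0(2)$ is a tower of double covers. These are branched only over the cusps $t_2=0,\infty$ and the elliptic point $t_2=-64$, and they have good reduction away from 2. By hypothesis, a first step must adjoin a square root of $c(t_2+64)$ or $ct_2(t_2+64)$ with $c\in\{-1,\pm2\}$. The resulting curve has no elliptic points and three cusps, two of which are conjugate. A second step would be branched exactly at that pair, giving $t_2\sim\pm1$ or $\pm2$. So there is at most one step, and all cusps have width at most 4.
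\end{proof}

\subsection{Points Near a Cusp.}\label{sec:cusp} Let $q$ be a prime with $n_q=-\ord_q(j)>0$, and fix a level $N$. Over $\C_q$ write $E=\C_q^\times/z_0^{N\Z}$, so that $\ord_q(z_0)=n_q/N$. We use the basis $\zeta,z_0$ of $E[N]$, where $\zeta$ is a primitive $N$-th root of unity. Let $u$ be the unipotent matrix fixing $\zeta$ and sending $z_0$ to $\zeta z_0$. If $q\nmid N$, then $u^{n_q}\in G(N)$ by the action of inertia.

\begin{prop}\label{cusp}
Suppose $J_1(N)(\Q)$ is finite and $x\in X_1(N)$ is an isolated point above $j$. If $w\mid N$ and $u^w\in G(N)$, then $n_q\leq w/(q-1)$. In particular, $q\mid2N$.
\end{prop}

\begin{proof}
Let $O$ be the orbit of $x$. For $z$ in the open unit disc of $\C_q$, put
\[
D(z)=\sum_{\pm(a,b)\in O}[\C_q^\times/z^{N\Z},\ \zeta^az^b].
\]
Then $D(z_0)=x$, and the limit $D(0)$ is supported on cusps. Since $O$ is stable under $u^w$, the class $\phi=[D(z)-D(0)]$ is an analytic function of $s=z^{N/w}$.

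An analytic map from an open disc to an abelian variety has constant reduction in the semistable model \cite{BL}. So $\phi$ takes values in the formal group. Its coordinates are power series in $s$ with integral coefficients and no constant term. At $z=z_0$ they therefore have valuation at least $n_q/w$.

The class $\phi(z_0)$ is torsion, by the hypothesis and the Manin--Drinfeld theorem. A formal group has no nonzero torsion point whose coordinates all have valuation greater than $1/(q-1)$. Thus if $n_q/w>1/(q-1)$, then $x$ is linearly equivalent to $D(0)\neq x$, a contradiction. For the last claim, take $w=\gcd(n_q,N)$ when $q\nmid N$.
\end{proof}

We now write $M$ for the level, and we identify $\PP^1(\Z/M\Z)$ with the set of cyclic subgroups of $E$ of order $M$. For a function $F$ on this set, define
\[
W(F)=\sum_{b\bmod M}F(\langle\zeta^bz_0\rangle)\,\zeta^b .
\]

\begin{prop}\label{coleman}
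Let $q\nmid2M$, and let $\chi$ be a trivial or quadratic character mod $M$. Let $F$ be a $\Z$-valued function with sum zero such that $F\circ g=\chi(\det g)F$ for all $g\in G$. Suppose some weight $2$ newform $f$ on $\Gamma_0(m)$, with $m\mid M$, has $L(f,\chi,1)\neq0$. Then $\ord_qW(F)\geq n_q/M$. If $W(F)\neq0$, then also $M\mid n_q$.
\end{prop}

\begin{proof}
We may assume $W(F)\neq0$. Since $F$ is invariant under $u^{n_q}$, we get $\zeta^{n_q}=1$, so $M\mid n_q$.

Let $\pi:X_0(M)\to X_0(m)$ send $(E,C)$ to $(E/C,(E[M]/C)[m])$. Put $Z(z)=\sum_CF(C)\,\pi(\C_q^\times/z^{M\Z},C)$. Galois acts on the divisor $Z(z_0)$ through $\chi$. So its image in the quotient $A_f$ of $J_0(m)$ is torsion by \cite[Corollary 14.3]{Kato}. The cuspidal divisor $Z(0)$ is also torsion. Hence the $q$-adic integral of $f$ from $Z(0)$ to $Z(z_0)$ vanishes:
\[
\sum_{n\geq1}c_nz_0^n/n=0 .
\]
Here $\sum c_nz^n\,dz/z$ is the pullback of the differential of $f$, and the $c_n$ are integral at $q$. The subgroup $\langle\zeta^bz\rangle$ contributes $f(\zeta^bz)$, weighted by $F$. A subgroup meeting $\mu_M$ in order $d>1$ contributes a series in $z^d$. So $c_1=W(F)$. Since $\ord_q(z_0)\geq1$ and $q>2$, each term with $n\geq2$ has valuation at least $2\ord_q(z_0)$.
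\end{proof}

The next lemma supplies the newform when $\chi$ is nontrivial. Its proof uses Manin's description of the homology of $X_0(m)$.

\begin{lem}\label{twist}
Let $p<\ell$ be odd primes and let $\chi_p$ be the quadratic character mod $p$. Some newform $f$ of level dividing $p\ell$ has $L(f,\chi_p,1)\neq0$.
\end{lem}

\begin{proof}
The arcs $\{a/p,\infty\}$ for $a\in\F_p^\times$ join the same two cusps of $X_0(p\ell)$. It suffices to show that the cycle $\sum\chi_p(a)\{a/p,\infty\}$ is nonzero in homology. Index the oriented edges of the Farey triangulation by $(x,y)\in\PP^1(\F_\ell)\times\PP^1(\F_p)$. Reversal acts on both coordinates by $z\mapsto-1/z$, and the triangles are the orbits of $z\mapsto-1/(z+1)$. The Atkin--Lehner involution $w_p$ carries our arcs to the distinct edges $(\infty,a)$. So it is enough to show that the complement of these edges is connected.

We may cross any edge with $x\neq0,\infty$. Hence for $0\leq x<\ell$, the triangles containing $(0,y)$ and $(x,y+x)$ are connected. Every triangle with an edge $(\infty,*)$ also has an edge $(0,*)$. So each component contains some $(0,y)$. For $1\leq x<\ell$, crossing the edge $(x,0)$ connects $(0,-x)$ to $(0,\infty)$. As $\ell>p$, these $x$ cover all residues mod $p$.
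\end{proof}

\subsection{Integral $j$-Invariants.}\label{sec:int}

\begin{prop}\label{integral}
Suppose $j\in\Z$ and $E(\C)=\C^\times/q^\Z$, with $L=-\log|q|\geq10$. Suppose $G_\ell$ is transitive on $V_\ell$ for all $\ell\mid M$. Let $O\subseteq V(M)$ be the orbit of a generator of $\mu_M$ under $G$ and the scalars, and put $\Lambda=\#V(M)/\#O$. Then
\[
(\Lambda-1)L<12\log M+20 .
\]
\end{prop}

\begin{proof}
By the Weil pairing, view $O$ as a set of characters $\xi$ of $E[M]$. It contains all characters of order $M$ which are trivial on $\mu_M$. The function $\varphi=\sum_{\xi\in O}\xi$ is Galois invariant. Let $\lambda_v$ be the N\'eron local heights, normalized as in \cite[Chapter VI]{Silverman}. Torsion points have canonical height zero, so
\[
\sum_{P\neq0}\varphi(P)\lambda_\infty(P)=-\sum_p\sum_{P\neq0}\varphi(P)\lambda_p(P).
\]
Since $j$ is integral, $\lambda_p(P)=0$ unless $P$ has $p$-power order, and the sum of $\lambda_p$ over the points of order $p$ is $\log p$. By transitivity, $\varphi$ equals $-\#O/(p^2-1)$ on points of order $p$, and it vanishes on points of order $p^a$ with $a\geq2$. So the right side is at most $\#O\sum_p\log p/(p^2-1)<0.57\,\#O$.

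For $P=q^{a/M}\zeta^b$ with $0\leq a<M$, we have
\[
\lambda_\infty(P)=\frac L2B_2(a/M)-\sum_{a'\equiv a\ (M)}\log|1-P_{a',b}| .
\]
Here $P_{a',b}$ is $q^{a'/M}\zeta^b$ if $a'\geq0$, and its inverse otherwise. Write $\xi(P)=\zeta^{k_1a+k_2b}$. By the Fourier series of $B_2$, the first term contributes
\[
\frac L2\Big(M^2\sum_{\gcd(n,M)=1}\frac1{2\pi^2n^2}-\frac{\#O}6\Big)=\frac L{12}\big(\#V(M)-\#O\big)
\]
to the left side. It remains to show that the second term contributes at least $-\log M-1.02$ for each $\xi$.

Replace $\log|1-P_{a',b}|$ by $\log|1-\rho P_{a',b}|$ with $\rho<1$, and include the terms with $P=0$. These extra terms add up to $-\log(1-\rho)$, with an error less than $0.01$. Expanding the logarithm and summing over $b$ and $a'$ gives
\[
\sum_{\pm}\ \sum_{m\geq1,\ m\equiv\pm k_2\ (M)}\frac{M\rho^m}{2m}\sum_{a'\in\Z}r_m^{|a'|}e^{ia'\theta_{m,\pm}},\qquad r_m=e^{-Lm/M},
\]
for certain real numbers $\theta_{m,\pm}$. The inner sum is a Poisson kernel, so it is at least $\max(0,1-2r_m)$. For each sign there is exactly one $m$ in each interval $(nM,(n+1)M]$. The total is therefore at least
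\[
\sum_{n\geq1}\frac{\rho^{(n+1)M}(1-2e^{-Ln})}{n+1}\geq-\log(1-\rho^M)-1.01 .
\]
Now subtract the extra terms and let $\rho\to1$.
\end{proof}

\section{Results for curves without an isogeny}

In this section we prove Theorem \ref{uniform}. So $E$ has no rational isogeny and $j\notin\cM$. We fix a vector $v=(v_\ell)\in\prod V_\ell$, and we must show that its orbit has density $\delta\geq1/12$.

There are three $j$-invariants with image $13\mathrm{S4}$ \cite{BDMTV2}. For each of them, $G_\ell=\GL_2(\Z_\ell)$ for all $\ell\neq13$ \cite{DGJ}. Also $\Delta\not\sim13$, since $j$ has a pole of order 13 at 3 or at 5. By Lemma \ref{three} and \eqref{goursat} we may discard 3 and then 2, leaving orbits of density $3/7$ and $4/7$. We exclude these three curves from now on.

\subsection{Preliminary Results} Let $T$ be the set of primes $p\geq5$ with $G(p)=p\mathrm{Nn}$. For $p\in T$, and for $p=3$ if $G(3)=3\mathrm{Nn}$, identify $V(p)$ with the Cartan subgroup $C_p=\F_{p^2}^\times$. Let $\kappa_p$ be the quadratic character of $C_p$. When $p\equiv2\pmod3$, let $\psi_p$ be a cubic character. Both are trivial on $\F_p^\times$. The field $K_p$ fixed by $C_p$ is imaginary quadratic.

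For $p\in T$, let $e_p\in\{1,3,4\}$ be the least ramification index over which a quadratic twist of $E$ becomes semistable at $p$.

\begin{lem}\label{local}
Let $p\in T$. Any prime $q$ dividing the denominator of $j$ satisfies $q\equiv\pm1\pmod p$ and $p\mid n_q$. Moreover, one of the following holds.
\begin{enumerate}
\item $e_p=1$, and $p$ may be discarded.
\item $e_p=4$, $p\equiv3\pmod4$, $\ord_p(j-1728)\geq3$, and each fiber of $\kappa_p$ on $V_p$ lies in one $\Gamma_p$-orbit.
\item $e_p=3$, $p\equiv2\pmod3$, $\ord_p(j)\geq4$, and each fiber of $\psi_p$ on $V_p$ lies in one $\Gamma_p$-orbit.
\item $p=7$, $e_7=3$, and each fiber of the norm $V_7\to\F_7^\times$ lies in one $\Gamma_7$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
The order of $p\mathrm{Nn}$ is prime to $p$. If an element has eigenvalues in $\F_p$, their ratio is $\pm1$. The first claim now follows from the Tate curve.

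Put $e=e_p$ and pass to the corresponding twist. The inertia subgroup $I'$ of index $e$ at $p$ acts trivially on torsion of order prime to $p$, so it maps into $\Gamma_p$.

Suppose the reduction is potentially ordinary. The ratio of the eigenvalues of inertia is then the cyclotomic character times the square of a character of order $e$. This forces $p=7$ and $e=3$. A generator of $I'$ acts as a reflection, and its normal closure contains the elements of norm one. The chief factors of $G_7$ of order 49 are covered by $\Gamma_7$, by \eqref{goursat}. These act transitively on lifts at each level, giving (4).

Now suppose the reduction is potentially supersingular, and let $h$ be the valuation of the Hasse invariant. If $h<1$, then $h\in\{\frac13,\frac12,\frac23\}$. Points outside the canonical subgroup would have valuation $h/(p^2-p)$ in the formal group, forcing $p\mid\#G(p)$. So $h\geq1$. This gives $\ord_p(j)\geq3$ if $e=3$, and $\ord_p(j-1728)\geq2$ if $e=4$. The first valuation is prime to 3 and the second is odd, so the stated bounds follow.

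Points of order $p^n$ now have valuation $1/(p^{2n-2}(p^2-1))$. Hence wild inertia is transitive on the fibers of $V_p\to V(p)$, and $I'$ acts on $E[p]$ as a cyclic group of order $(p^2-1)/e$. If $e=1$, this group is $C_p$. If $e=4$, a generator $g$ of tame inertia generates $C_p$, and $g^2$ acts as $-I$ away from $p$. So $\Gamma_p$ contains $-g^2$, which generates $C_p^2$. If $e=3$, the group is $C_p^3$, unless $p=5$ and it is generated by an element of order 8 outside $C_5$. The normal closure of such an element is transitive on $V(5)$.
\end{proof}

Let $\cQ$ and $\cC$ be the sets of primes in cases (2) and (3). We record three facts.
\begin{itemize}
\item If $p\in\cQ$, then $p\geq7$ and $\ord_p(\Delta)$ is odd.
\item If $\cC\neq\emptyset$ or case (4) occurs, then $j$ is not a cube.
\item If $\cC\neq\emptyset$, then $7\notin T$, since $7\mathrm{Nn}\cap\SL_2(\F_7)$ has no element of order 3.
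\end{itemize}

The following table attaches transitive $G$-sets of size 2 and 3 to certain primes $\ell$. In each row, $V_\ell$ maps equivariantly onto the product of the sets shown, with fibers of equal measure. The last column gives the field cut out by the sign character of the unprimed set of size 3.
\[
\begin{array}{l|c|c|c}
&\text{size 2}&\text{size 3}&\text{sign field}\\\hline
\ell=2&&\Omega_2=V(2)&\Q(\sqrt\Delta)\\
G(3)=3\mathrm{Nn},\ G_3\neq9\mathrm{Nn}&\Omega_3&&\\
G_3=9\mathrm{Nn}&\Omega_3&\Omega_9,\ \Omega_9'&K_3\\
G_3=9\mathrm{XE}&&\Omega_9,\ \Omega_9'&\Q(\sqrt{-3})\\
G(5)=5\mathrm{S4}&&\Omega_5=V(5)/Q_8&\Q(\sqrt5)\\
\text{case (4)}&\Omega_7&\Omega_7'&\\
p\in\cQ&\Omega_p&&\\
p\in\cC&&\Omega_p&K_p
\end{array}
\]
A set of size 2 consists of the values of $\kappa_p$, and $G$ acts on it by a character $\eta_p$. For $p\in\cC$, the set $\Omega_p$ consists of the values of $\psi_p$. In case (4), $\Omega_7\times\Omega_7'=\F_7^\times$. The product $\Omega_9\times\Omega_9'$ is the quotient of $V(9)$ by the normal subgroup $\F_9^\times$ or $Q_8$ of $G(9)$, and $G$ acts on it through $S_3\times\Z/3\Z$. The action on $\Omega_9'$ or $\Omega_7'$ is through the cubic subfield of $\Q(\zeta_9)$ or $\Q(\zeta_7)$. Scalars act trivially on the unprimed sets.

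\begin{lem}\label{fibers}
Let $\ell$ be an odd prime in the table. Each fiber of $V_\ell$ over its sets lies in one $\Gamma_\ell$-orbit, with two possible exceptions:
\begin{enumerate}
\item $G(5)=5\mathrm{S4}$, and the projective representation $G\to S_4$ factors through $G_2$;
\item $G(3)=3\mathrm{Nn}$, and $\Gamma_3\subseteq\{\pm I\}$ modulo $3$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\ell\in T$ this is Lemma \ref{local}. By \eqref{goursat}, the groups $\Gamma_3$ and $\Gamma_5$ cover all chief factors of order 9, 27, or 125. Theorem \ref{images}(4),(5) then shows that they are transitive on the fibers over $V(\ell)$, or over $V(9)$ in the cases $9\mathrm{Nn}$ and $9\mathrm{XE}$. For $9\mathrm{XE}$, apply Lemma \ref{three}. For $5\mathrm{S4}$, the argument which begins the proof of that lemma shows that $\Gamma_5$ contains $Q_8$ modulo 5, unless (1) holds. Finally, a normal subgroup of $3\mathrm{Nn}$ which is not contained in $\{\pm I\}$ contains $C_3^2$.
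\end{proof}

Consider any collection of transitive $G$-sets of size 3. Choose bijections $\psi_i$ from them to $\mu_3$, and let $\varepsilon_i$ be their sign characters. The image of $G$ in $\prod S_3$ has a normal Sylow 3-subgroup $U\subseteq\prod A_3$, of index $3^{k_3}$, say. The $U$-invariant monomials $\Psi=\prod\psi_i^{n_i}$ form an $\F_3$-space of dimension $k_3$.

Since $U$ is normal, this space has a basis of monomials in each of which all factors have the same sign character $\varepsilon$. We call such a nontrivial monomial a \textbf{cubic relation}. After multiplying it by a cube root of unity, we have
\[
\Psi\circ g=\Psi^{\varepsilon(g)}\quad\text{for all }g\in G.
\]
If only unprimed sets occur, then $\Psi+\overline\Psi$ is a $G$-invariant primitive function. Its level is the product of the subscripts of those sets.

\subsection{Split Cartan Primes} Suppose $G(q)\subseteq q\mathrm{Ns}$ for some $q\in\{3,5,7\}$. Then $T=\emptyset$ by Theorem \ref{curves}(2). By Proposition \ref{excl}(1),(2), the prime $q$ is unique and $k=1$. If $G(5)=5\mathrm{S4}$, then $q=7$ by Proposition \ref{excl}(3). In that case $\Omega_5\not\cong\Omega_2$, as otherwise $G$ would fix a primitive function of level 70. So Lemma \ref{two}(1) applies, and the prime 2 lowers the density by a factor of at most 3.

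The orbit of $v_q$ has density at least $2/(q+1)\geq1/4$. It remains to show that its stabilizer is transitive on the product of the $V_\ell$ for the other odd primes. There is nothing to prove if $q=3$.

Suppose $G(3)=3\mathrm{Nn}$ and the stabilizer is intransitive on $V(3)$. Then $\eta_3$ is trivial on it, so $\eta_3$ is a character of $G(q)$. Scalars are squares in $G(q)$, so $\eta_3$ is trivial on the stabilizer of the line $\langle v_q\rangle$ mod $q$. Extend $g\langle v_q\rangle\mapsto\eta_3(g)$ by zero to $\PP^1(\F_q)$ and multiply by $\kappa_3$. This is an invariant primitive function of level 15 or 21, which is impossible.

By the proof of Lemma \ref{fibers}, only the sets $\Omega_5,\Omega_9,\Omega_9'$ remain. These are independent of one another, having different sign characters. This suffices if $q=5$, since $5\mathrm{Ns}$ is a 2-group. The Sylow 3-subgroup of $7\mathrm{Ns}$ acts faithfully on a pair of sets of size 3. One corresponds to the cubic subfield of $\Q(\zeta_7)$. The other consists of the values of $(x/y)^2$ on the lines $(x:y)$ other than the axes. A cubic relation would involve the second set and one of $\Omega_5,\Omega_9$. Extending it by zero would give an invariant primitive function of level 35 or 63. So there is none, and $\delta\geq1/12$.

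\subsection{Counting Relations}\label{count} From now on no odd prime has image in $q\mathrm{Ns}$, so $G_\ell$ is transitive on $V_\ell$ for every odd $\ell$. We first deal with the exceptions in Lemma \ref{fibers}.

Suppose $j$ is a cube. Then $\cC=\emptyset$, and $\Delta\not\sim1,-1,-2,-3,5$ by Proposition \ref{excl}(5). If $G(5)=5\mathrm{S4}$, we may therefore discard 5 by \eqref{goursat}. If $\Delta\sim2$, then $\cQ=\emptyset$ and $k=1$, so $\delta\geq1/3$ by Lemma \ref{two}(1). Otherwise we claim that exception (2) does not occur. If it did, the map from $G$ onto the dihedral group $G(3)/\{\pm I\}$ would factor through the primes other than 3. For $p\in\cQ$, the group $G_p/\Gamma_p$ is abelian modulo a pro-$p$ group. So elements which are trivial at 2 would map into the center, and we would get $\sqrt{-3}\in\Q(E[2^\infty])$. By Lemma \ref{two}(2), all three quadratic subfields of the dihedral extension would lie in $\Q(\zeta_8,\sqrt\Delta)$. Hence $\ord_p(\Delta)$ would be even for all $p\geq5$, and $\cQ=\emptyset$.

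We are left with $S=\{2,3\}$, and we finish this case directly. The Cartan subgroup $R^\times\subseteq G_2$ is transitive on $V_2$. Its image in $G_2/\Gamma_2\cong G_3/\Gamma_3$ is abelian, and the quotient has Sylow 3-subgroup of order at most 3. The group $\Gamma_3$ contains $-I$ modulo 3. Indeed, otherwise $R^\times\rtimes\langle s\rangle$ would map onto $3\mathrm{Nn}$, with $R^\times$ mapping onto $C_3$ and $-1$ mapping to $-1$. Write $-1=\sqrt{-3}/s(\sqrt{-3})$. Then $\sqrt{-3}$ would map to an element of order 4, so the scalar $-3$ would map to $-1$. The quadratic character of $C_3$ would pull back to a character $\chi$ of the norm with $\chi(3)=1$. Also, the scalar $x\,s(x)$ would map to $\chi(x\,s(x))$, so $\chi$ would be the character of $\Q(\sqrt{-2})$. The three quadratic subfields of $\Q(E[3])$ would be $\Q(\sqrt{-2})$, $\Q(\sqrt\Delta)=K_3$, and $\Q(\sqrt{-2\Delta})$. The first two are imaginary and the third is real, so none could be the subfield $\Q(\sqrt{-3})\neq K_3$. Thus $-I\in\Gamma_3$, the orbits of $\Gamma_3$ on $V_3$ have density at least $\frac14\cdot\frac13$, and $\delta\geq1/12$. So we may assume that exception (2) does not occur.

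In exception (1) we have $\Delta\sim5$ and $\Omega_5\cong\Omega_2$. The group $R^\times\subseteq G_2$ is transitive on $V_2$, and its image in $S_4$ centralizes a 3-cycle. So the stabilizer of $v_2$ maps onto a subgroup of order at least 8. By Lemma \ref{two}(2), $\zeta_5\notin\Q(E[2^\infty])$. So the kernel of $G\to G_2$ contains all scalars mod 5. Hence the orbit of $(v_2,v_5)$ has density at least $1/3$. This is the loss predicted by the relation between $\Omega_2$ and $\Omega_5$. In this case, read $(v_2,v_5)$ for $v_2$ in the next paragraph.

A \textbf{quadratic relation} is a nontrivial product of the $\eta_p$ which is trivial on the stabilizer of $v_2$. Let $k_2$ be the number of independent quadratic relations. Let $k_3$ be as above, for all the sets of size 3 in the table. We fix in turn $v_2$, the coordinates in the sets of size 2, and the remaining coordinates. At the last step the stabilizer still induces every element of $U$ which is trivial on $\Omega_2$. Thus
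\begin{equation}\label{bound}
\delta\geq\delta_2\cdot2^{-k_2}3^{-k_3},
\end{equation}
where $\delta_2\geq1/2$ is the density of $G_2v_2$. The sets $\Omega_9,\Omega_9',\Omega_7'$, and $\Omega_5$ in the case $5\mathrm{S4}$, are independent. So $k_3\leq\#\cC+1$. Also $k_2\leq\#\cQ+1$, with $k_2\leq\#\cQ$ if $\cC\neq\emptyset$. In particular, $\delta\geq1/12$ if $\cC=\cQ=\emptyset$.

Assume from now on that $\cC\cup\cQ\neq\emptyset$. We claim $\delta_2=1$. Otherwise \eqref{ns4} holds with $(a-2)^2+8$ a square. Since $j$ is integral at 2 by Lemma \ref{local}, this forces $a\in\Z_2^\times$, so $\ord_2(j)=2$. The inertia group at 2 then acts through a group of order 3, 6, or 24. In the first two cases, a twist has good reduction over a field of ramification index 3, with $\ord_2(c_4)=2/3$. This is impossible since $c_4\equiv a_1^4\pmod8$. In the last case the group is $\SL_2(\F_3)$, which does not embed in $p\mathrm{Nn}$.

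Now suppose, for a contradiction, that $\delta<1/12$. Then
\begin{equation}\label{many}
2^{k_2}3^{k_3}\geq16 .
\end{equation}
No cubic relation involves a primed set. Indeed, such a relation would require $\Delta\sim1$. Then $\cQ=\emptyset$ and $\cC\neq\emptyset$, and this excludes $9\mathrm{XE}$, $9\mathrm{Nn}$, and case (4).

If $k_2>0$, then $\cQ\neq\emptyset$, so Lemma \ref{two}(2) applies. A quadratic relation $\prod_{p\in\Sigma}\eta_p$ is a character of $G_2$ which is trivial on a reflection. Hence it gives a $G$-invariant function
\begin{equation}\label{quad}
F=\chi(\mathrm{N}_{R/\Z_2}v_2)\prod_{p\in\Sigma}\kappa_p(v_p)
\end{equation}
of level $m\prod_{p\in\Sigma}p$. Here $\chi$ is a character of conductor $m\in\{1,4,8\}$.

\subsection{Proof of Theorem \ref{uniform} for Integral $j$} One of $\cQ,\cC$ has at least two elements. For suppose not. If $\cC=\emptyset$, then $2^{k_2}3^{k_3}\leq12$. If $\#\cC=1$, then \eqref{many} forces $k_2=1$ and $k_3=2$. Then $\Omega_2$ is related to a set coming from $9\mathrm{XE}$ or $5\mathrm{S4}$, so $\Delta\sim-3$ or $5$. This contradicts $\cQ\neq\emptyset$.

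By Lemma \ref{local}, we have $|j-1728|\geq77^3$ or $|j|\geq55^4$. Write $E(\C)=\C^\times/q^\Z$ with $|q|$ minimal. Then $q$ is real and $|j-1/q|\leq2079$. Hence $L=-\log|q|>13$, and $L>16$ if $\cQ=\emptyset$. Let $M$ be 72 times the product of the primes in $\cQ\cup\cC$, with an extra factor 7 in case (4). Then
\[
12\log M\leq12\log504+4\log|j-1728|+3\log|j|<7L+75 .
\]

We apply Proposition \ref{integral}. Each function \eqref{quad} is constant on $O$. Complex conjugation preserves $\mu_M$. So a cubic relation with imaginary sign field takes the value 1 at $\mu_M$, and hence on all of $O$. The functions $\chi\circ\mathrm N$, $\kappa_p$, and $\psi_i$ are independent and equidistributed on $V(M)$. If all cubic relations have imaginary sign field, we conclude that $\Lambda\geq16$. Then $15L<7L+95$, contradicting $L>13$.

The only other possibility is that $\Omega_2$ is related to the set coming from $5\mathrm{S4}$. Then $\cQ=\emptyset$, $k_2=0$, and $k_3\geq3$. The remaining relations give $\Lambda\geq9$, while $12\log M<3L+52$. So $8L<3L+72$, contradicting $L>16$. \qed

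\subsection{Proof of Theorem \ref{uniform} for Non-Integral $j$} Let $q$ divide the denominator of $j$, and let $p_0=\max T$. By Lemma \ref{local}, we have $q\geq11$ and
\begin{equation}\label{qbig}
q^2>24\prod_{r\in T}r,\qquad\prod_{r\in T}r\ \Big|\ n_q .
\end{equation}
We will use a relation whose level $M$ is prime to $p_0$. Once we know $M\mid n_q$, it follows that $n_q/M\geq p_0$. Removing the sets attached to $p_0$ lowers $k_2$ or $k_3$ by at most one. If $j$ is a cube, then $k_3\leq1$ and so $k_2\geq3$. By \eqref{many}, one of the following holds:
\begin{enumerate}
\item[(A)] there is a quadratic relation which avoids $p_0$ and involves a prime $\geq7$;
\item[(B)] $j$ is not a cube, and there are two independent cubic relations avoiding $p_0$.
\end{enumerate}

For a product of functions of coprime levels, the sum $W$ factors into local sums. Let $r$ be a non-split Cartan prime and let $\theta$ be a nontrivial character of $C_r/\F_r^\times$. Up to a root of unity, the local sum is
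\[
W_r(\theta)=\sum_{b\in\F_r}\theta(b+\beta)\zeta_r^b,\qquad\text{where }\beta\in\F_{r^2}^\times,\ \beta^r=-\beta .
\]
It is congruent to $-1$ modulo $1-\zeta_r$, so it is nonzero. The substitution $b\mapsto-b$ shows that it is real. By Parseval's identity, its square has mean $r+1$ as $\zeta_r$ runs over the primitive $r$-th roots of unity. If $\theta^6=1$, the product of these $r-1$ conjugates is a real element of $\Z[\zeta_3]$, hence a nonzero integer. Therefore
\begin{equation}\label{norm}
q^{\ord_qW_r(\theta)}\leq(r+1)^{(r-1)/2}\leq r^{r/2}.
\end{equation}

\emph{Case} (A). Let $F$ be as in \eqref{quad}. Its level is divisible by 14, by 21, or by a prime $r\geq11$ with $r\neq13$. So there is a newform $f$ of level dividing $M$ with $L(f,1)\neq0$; for prime level see \cite{Mazur77}. If $m>1$, the local sum at 2 has the form $2\sum_{0\le b<m/2}\pm\zeta_m^b$. It is nonzero, and its norm is at most $8^4$. By Proposition \ref{coleman} and \eqref{norm},
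\[
q^{p_0}\leq q^{\ord_qW(F)}\leq8^4\cdot4\prod_{r\in\Sigma,\ r\geq7}r^{p_0/2}.
\]
Since $p_0\geq11$ and $p_0\notin\Sigma$, this contradicts \eqref{qbig}.

\emph{Case} (B). Choose a cubic relation avoiding both $p_0$ and $\Omega_9$. If its level is 10, choose instead one avoiding $p_0$ and $\Omega_2$. If this second relation involves $\Omega_9$, then $\ord_3(\Delta)$ is odd. So $\Delta\not\sim5$, and the relation of level 10 shows that $5\in T$. Level 45 is impossible by Proposition \ref{excl}(1). We thus have a relation $\Psi$ involving a prime $\ell\geq11$ of $\cC$, such that one of the following holds:
\begin{itemize}
\item $M=2\ell$;
\item $M=9\ell$ and $5\in T$;
\item $\Psi$ involves a second prime $p\in\cC$, with $p<\ell$.
\end{itemize}
Put $F=\Psi+\overline\Psi$. Proposition \ref{coleman} applies to $F$, with a newform of level $\ell$. The local sum at 2 is $\sqrt{-3}$ times a unit. At least one of the local sums of $\psi_9$ and $\overline\psi_9$ is nonzero, because $\psi_9+\overline\psi_9$ is rational, primitive, and nowhere zero.

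In the first two cases we have $W(F)\neq0$. Indeed, $W_\ell(\psi_\ell)$ and $W_\ell(\overline\psi_\ell)$ are linearly independent over $\Q(\zeta_9)$, since no nontrivial combination of $\psi_\ell(b+\beta)$ and its conjugate is constant in $b$. By Parseval's identity, the norm of $W(F)$ is at most $(4M^2/\phi(M))^{\phi(M)/2}$. So $q^{p_0}\leq(18\ell)^{\ell/2}$ in the first case, and $q^{5p_0}\leq(60\ell)^{3\ell}$ in the second. Both contradict \eqref{qbig}.

In the third case $W(F)$ is a sum of two products, and its degree is too large for this argument. We separate the two terms with a second equation. Define
\[
F'=\kappa_p\cdot(\Psi+\overline\Psi)\ \text{ if }p\equiv1\ (\mathrm{mod}\ 4),\qquad
F'=\kappa_p\cdot(\Psi-\overline\Psi)/\sqrt{-3}\ \text{ if }p\equiv3\ (\mathrm{mod}\ 4).
\]
We have $\kappa_p\circ g=\chi_p(\varepsilon(g)\det g)\,\kappa_p$, and so $F'\circ g=\chi_p(\det g)F'$. By Lemma \ref{twist}, Proposition \ref{coleman} applies to $F'$ as well.

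Let $\psi$ be the cubic character of $C_p$ occurring in $\Psi$. Let $A$ and $A'$ be the products of the local sums of $\Psi$ and $\overline\Psi$ away from $p$, with roots of unity absorbed. Up to $q$-adic units,
\[
W(F)=W_p(\psi)A+W_p(\overline\psi)A',\qquad W(F')=W_p(\kappa_p\psi)A\pm W_p(\kappa_p\overline\psi)A'.
\]
Let $D=\pm W_p(\psi)W_p(\kappa_p\overline\psi)-W_p(\overline\psi)W_p(\kappa_p\psi)$ be the determinant of this system.

We check that $D\neq0$ by working modulo $(\zeta_p-1)^2$, identifying $\Z[\zeta_3]/p$ with $\F_{p^2}$. As $b$ runs over $\F_p$, the element $y=(b+\beta)/(b-\beta)$ runs over $\mu_{p+1}\setminus\{1\}$, and $b=\beta(y+1)/(y-1)$. If $\theta(b+\beta)\equiv y^n$ with $1\leq n\leq p$, then
\[
W_p(\theta)\equiv-1+\beta(1-2n)(\zeta_p-1),\qquad
W_p(\theta)/W_p(\overline\theta)\equiv1-2\beta(1-2n)(\zeta_p-1).
\]
The characters $\psi$ and $\kappa_p\psi$ have different exponents $n$. So the two ratios are neither equal nor opposite, and $D\neq0$.

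One of $A,A'$ is nonzero, say $A$. Then $W(F)$ and $W(F')$ are not both zero, so $M\mid n_q$ and $\ord_q(DA)\geq p_0$. As in \eqref{norm}, the Cauchy--Schwarz inequality gives $q^{\ord_qD}\leq(2p+2)^{p-1}\leq(2p)^p$. A local sum at 9 has norm at most $9^6$. Hence
\[
q^{p_0}\leq9^6\Big(4p\prod_{r\mid M,\ r\geq5}r\Big)^{p_0/2}<\Big(24p_0\prod_{r\mid M,\ r\geq5}r\Big)^{p_0/2},
\]
where the last step uses $p_0\geq17$. This contradicts \eqref{qbig}, and Theorem \ref{uniform} is proved. \qed

\section{Results for curves with an isogeny}

The following result completes the proof of Theorem \ref{main}, in view of Example \ref{four}, Theorems \ref{uniform} and \ref{known}, and Lemma \ref{table}.

\begin{prop}\label{isog}
If $E$ has a rational isogeny of prime degree and $j\notin\cK\cup\cM$, then no point of $X_1(N)$ above $j$ is isolated.
\end{prop}

Suppose $x\in X_1(N)$ is such a point, with $N$ minimal. By $\S\ref{orbits}$, we have $\ord_\ell(N)\leq n$ whenever each fiber of $V_\ell\to V(\ell^n)$ lies in one $\Gamma_\ell$-orbit. By Theorem \ref{known}, $\deg(x)$ is even and $N$ is not a prime power. In particular, $X_1(N)$ has genus at least 2.

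By the work of Mazur and Kenku \cite{Mazur78,Kenku}, the set of primes $p$ for which $E$ has a rational $p$-isogeny is $\{2,3\}$, $\{2,5\}$, or one of the single primes $2,3,5,7,13$. At any other prime $\ell\geq5$ we have $G(\ell)=\GL_2(\F_\ell)$. Indeed, Theorem \ref{curves}(2) excludes $\ell\mathrm{Nn}$. Proposition \ref{excl}(1) and Theorem \ref{curves}(4) exclude $7\mathrm{Ns}$. Proposition \ref{excl}(3) and Theorem \ref{curves}(3) exclude $5\mathrm{S4}$ and its subgroup $5\mathrm{Ns}$. The three curves with image $13\mathrm{S4}$ have no isogeny.

If $E$ has a $p$-isogeny with $p\geq5$, then $G_3\neq9\mathrm{XE}$. Otherwise $E$ has potentially good reduction at 3, where inertia acts through a group of order divisible by 4. The isogeny character is faithful on this group. But by local class field theory its order on inertia divides $2\cdot3^n$ for some $n$.

\subsection{No Rational Point of Order 2} We consider each isogeny degree $p$ separately. By Proposition \ref{excl}(2), we have $k=1$ unless $p=13$.

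\emph{The case $p=7$.} By Theorem \ref{curves}(3) and Lemma \ref{three}, we may discard 3. Theorem \ref{images}(2) and Lemma \ref{two}(1) give $N\mid14$, but $X_1(14)$ has genus 1.

\emph{The case $p=5$.} Here $G(2)=S_3$ by Theorem \ref{curves}(3). If 3 can be discarded then so can 2, and $N$ is a prime power. So $j=\gamma^3$, and $G(3)=3\mathrm{Nn}$ by Proposition \ref{excl}(1). Any $S_3$-quotient of $G_3$ has sign field $K_3=\Q(\sqrt{-3d})$. Since $\Delta\sim(\gamma-12)d$, Proposition \ref{excl}(9) shows that this field is not $\Q(\sqrt\Delta)$. So we may discard 2.

If $25\mid N$, then $E$ is isogenous to a curve with image in $5\mathrm{Cs}$. By Proposition \ref{excl}(4), that curve has $j$-invariant in $\cM$. Its adelic index is divisible by 90, so it is not one of the three curves in the proof of Lemma \ref{table}, and we get $j\in\cK$. Hence $N\mid15$, but $X_1(15)$ has genus 1.

\emph{The case $p=3$.} Lemma \ref{two}(1) gives $N=2\cdot3^b$. Since 2 cannot be discarded, the common quotient $G_2/\Gamma_2\cong G_3/\Gamma_3$ has order exactly divisible by 3. The group $G_3$ acts on each of its chief factors of order 3 either trivially or by the determinant. So $\Delta\sim1$ or $-3$. By Proposition \ref{excl}(5), $E$ has no cyclic 9-isogeny and $G(3)\not\subseteq3\mathrm{Cs}$. Hence $G_3$ has level dividing 9. Taking cubes, $\Gamma_3\supseteq I+27M_2(\Z_3)$, so $N\in\{18,54\}$.

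The image of $x$ on $X_1(9)$ has degree divisible by 3. Otherwise the normal Sylow 3-subgroup of $G(9)$ would fix a point of order 9, and hence the Galois module it generates. That module would be cyclic or contain $E[3]$, and we have excluded both. Since $X_1(18)$ has genus 2, we get $N=54$ and $27\mid\deg(x)$. But $\deg(x)$ is even and $X_1(54)$ has genus 52.

\emph{The case $p=13$.} By Theorem \ref{curves}(3), we may discard 3, and $G(2)=S_3$. If $k=1$ we may also discard 2. So \eqref{ns4} holds. With $t=t_{13}$, we also have
\[
j=(t^2+5t+13)(t^4+7t^3+20t^2+19t+1)^3/t .
\]
If $t\equiv1\pmod4$, then $\ord_2(j)=12$. If $t\equiv3\pmod4$, then $j/64\equiv1\pmod8$. On the other hand, suppose $\ord_2(a)\geq0$ in \eqref{ns4}. Then either $j/64\equiv3\pmod8$, or $\ord_2(j)\in\{2,10\}$, or $\ord_2(j)\geq15$. We conclude that $\ord_2(j)<0$. So \eqref{ns4} shows that
\begin{equation}\label{fourth}
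-j/4\ \text{ is a fourth power in }\Q_2 .
\end{equation}

By the Tate curve at 2, the group $G(8)$ has an element of trace 4 and determinant 3. The normalizer of a non-split Cartan subgroup mod 8 has none. So $k=2$ and $N\mid52$.

We apply Proposition \ref{cusp} at each prime $q$ in the denominator of $j$. If the kernel of the isogeny is $\mu_{13}$, we may take $w\mid4$. Otherwise $13\mid n_q$ and $w\mid 52$. It follows that $q=2$ and $|\ord_2(t)|\leq4$. By \eqref{fourth}, $\ord_2(t)=\pm2$.

The isogenous curve has parameter $13/t$ and the same group $G_2$, so it also satisfies \eqref{fourth}. We may thus assume that $t$ is $4$, $-4$, $1/4$, or $-1/4$. The odd part of $-j/4$ is then 11, 5, 7, or 9 modulo 16, contradicting \eqref{fourth}.

\subsection{Isogenies of Degree 10 and 6} Now $G_2$ is a pro-2 group.

\emph{Degree $10$.} By Proposition \ref{excl}(7), $j$ is not a cube, so we may discard 3. There is no rational cyclic 50-isogeny, so $25\nmid N$. The group $G_2/\Gamma_2$ is abelian of exponent dividing 4.

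By Theorem \ref{images}(7), each cusp of $X_{G_2}$ has width at most 4, and at most one has width 4. Such a cusp is rational. So for a corresponding transvection $u$, the element $u^4$ is conjugate in $G_2$ to its inverse. In all cases $u^8\in\Gamma_2$, and therefore $N\mid40$. The four rational cusps of $X_0(10)\cong\PP^1$ exhaust its $\F_3$-points. So $\ord_3(j)<0$, contradicting Proposition \ref{cusp}.

\emph{Degree $6$.} The group $\Gamma_3$ contains the Sylow pro-3 subgroup of $G_3$.

Suppose first that $G_3$ is the full preimage of $3\mathrm B$. Then $9\nmid N$. Up to $\Gamma_3$, the stabilizer of $v_3$ is the kernel of one of the two diagonal characters of $E[3]$. Its projection to $G_2$ is the 2-adic image of the twist of $E$ by that character. This has level dividing 32, so $N\mid96$.

Otherwise, Theorem \ref{images}(3) and Proposition \ref{excl}(7) show that $G_3$ has level dividing 9, and that the isogeny class of $E$ contains a cyclic 9-isogeny. It therefore contains no cyclic 4-isogeny. The quotient $G_2/\Gamma_2$ has exponent dividing 2. By Proposition \ref{excl}(8) and Lemma \ref{six}, $\Gamma_2\supseteq\Gamma(8)$, so $N\mid72$.

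In both cases Proposition \ref{cusp} gives potentially good reduction at every prime $q\geq5$. Inertia at $q$ has no element of order 3 or 4, because $E[2]$ and $E[3]$ are reducible. So a twist of $E$ has good reduction outside $\{2,3\}$, and $j\in\cK$.

\subsection{Only Isogenies of 2-Power Degree} If $G(3)=\GL_2(\F_3)$, then $\Gamma_3$ contains all elements of $G_3$ with determinant 1 mod 3. These act transitively on $V_3$, so $N$ is a prime power. Thus $G(3)$ is $3\mathrm{Nn}$ or $3\mathrm{Ns}$, and we may write $t_2=64r^3$. The isogenous curve has parameter $1/r$. By Proposition \ref{excl}(5),(6), the isogeny class contains no cyclic 4-isogeny. Theorem \ref{images}(5),(6) gives $N=2^a\cdot3$ and $G_2\supseteq\Gamma(16)$.

If $N\mid96$, then Proposition \ref{cusp} gives $r\in\Z[1/6]^\times$. We call elements of this group \textbf{units}.

\begin{lem}\label{dioph}
Let $y$ be a unit.
\begin{enumerate}
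\item If $y^2-y+1$ is a square, then $y\in\{1,8/3,3/8\}$.
\item If $y^3+1$ is a unit times a square, then $y\in\{\pm1,2,1/2\}$.
\item $8y^6+4y^3+1$ is not a unit times a square.
\end{enumerate}
\end{lem}

\begin{proof}
Write $y=A/B$ in lowest terms.

(1) If $|A|=1$ or $|B|=1$, then $y=1$. Otherwise, by symmetry we may take $A=\pm2^a$ and $B=3^b>1$. We have $(2C)^2-(2A-B)^2=3B^2$ with $3\nmid2A-B$, so $2|2A-B|=3B^2-1$. Thus $4A$ is $(3B-1)(B+1)$ or $-(3B+1)(B-1)$. The two factors have greatest common divisor at most 4, and we get $(A,B)=(8,3)$.

(2) The odd number $A^2-AB+B^2$ is prime to $A+B$ away from 3. So it is a square or 3 times a square. In the first case apply (1), noting that $8+3=11$. In the second case $3\nmid AB$, so $y=\pm2^a$. Reduction mod 4 gives $|a|\leq1$, and the claim follows.

(3) The number equals $(y^2+(y-1)^2)\big((2y^2+y)^2+(y+1)^2\big)$. The factors are coprime away from 6, and they are sums of two squares. So each would be a square or twice a square. Using the symmetry $y\mapsto1/(2y)$, we may assume that $B$ is odd and positive. Then both factors are squares.

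If $B=1$, the second factor lies strictly between consecutive squares unless $y=-1$. In that case the first factor is 5. If $B=3^b>1$, then $A=\pm2^a$ and $A^2+(A-B)^2$ is a square. This forces $a\geq1$ and $|A-B|=A^2/4-1$. So $B=(A/2+1)^2-2$ or $B=2-(A/2-1)^2$, and both are impossible mod 3.
\end{proof}

Let $K\supseteq G_2$ be the smallest group for which $X_K$ is a cover of $X_0(2)$ branched only at the two cusps. Then $X_K$ is the line with coordinate $w$, where $r^3=c_0w^m$, the degree $m$ is a power of 2, and $c_0\in\Z[1/2]^\times$. Its elliptic points are the roots of $1+c_0w^m$. It has two cusps, of widths $m$ and $2m$. So $K$ has two orbits on $V_2$, of densities $1/3$ and $2/3$.

\begin{lem}\label{gens}
Let $H\subseteq\SL_2(\Z_2)$ be an open subgroup which is upper triangular mod $2$ and contains all elliptic elements of $\Gamma_0(2)$. Then $H/\{\pm I\}$ has at most $4$ independent quadratic characters.
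\end{lem}

\begin{proof}
The group $\Gamma(4)$ is uniform of dimension 3, so $H\cap\Gamma(4)$ needs at most 3 generators. The image of $H/\{\pm I\}$ mod 4 lies in a dihedral group, so it needs at most 2. Finally,
\[
\left(\mat1{-1}2{-1}\mat3{-5}2{-3}\right)^2=\mat{-7}{12}{-24}{41}
\]
is a square in $H$ which lies in $\Gamma(4)$ but not in $\Gamma(8)$. So one of these five generators can be chosen to be redundant.
\end{proof}

\begin{lem}\label{noncyclic}
If $r$ is a unit, then $G_2=K$.
\end{lem}

\begin{proof}
Otherwise $E$ gives a point on a modular double cover $X^2=cw^\epsilon f(w)$ of $X_K$. Here $c\in\Z[1/2]^\times$, $\epsilon\in\{0,1\}$, and $f$ is a nonconstant factor of $1+c_0w^m$ with constant term 1. By Capelli's theorem, each irreducible factor of $f$ has one of the forms
\[
1+Y\qquad\text{or}\qquad1+2Z+2Z^2\ \text{ with }4Z^4=Y .
\]
In both forms $Y$ is a monomial in $w$, with either $Y=r^3$ or $Y^{2^i}=-r^3$ for some $i\geq1$. The values of distinct factors at our point are coprime away from 6. So each is a unit times a square.

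The value of $Y$ is the cube of a unit. In the second form, this makes $Z$ twice a cube, which Lemma \ref{dioph}(3) excludes. In the first form, Lemma \ref{dioph}(2) gives $Y\in\{\pm1,8^{\pm1}\}$. The values $r=\pm1$ are CM, so $Y=8^{\pm1}$. Only one factor can have this value, so $f=1+Y$.

If $Y^{2^i}=-r^3$, the rotations of the $w$-line produce $2^i$ double covers with disjoint sets of elliptic branch points. Lemma \ref{gens} gives $i\leq2$. Hence $r^{\pm3}\in\{8,-64,-4096\}$. The first two cases are CM. In the third, $1-4096=-3^2\cdot455$, and a twist of $E$ has conductor $2\cdot455^2=414050$. So $j\in\cK$.
\end{proof}

We now finish the proof of Proposition \ref{isog}. There are three cases.

\emph{Case 1: $G(3)=3\mathrm{Ns}$.} This group has exponent 4. By Proposition \ref{excl}(8) and Lemma \ref{six}, $\Gamma_2\supseteq\Gamma(16)$. So $N\mid48$ and $r$ is a unit. Since $r^2-r+1\sim d\sim1$, Lemma \ref{dioph}(1) gives $r^{\pm1}=8/3$. Then $r^{\pm3}+1=7^2\cdot11/27$, and a twist of $E$ has conductor $2\cdot3\cdot11^2$. So $j\in\cK$.

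\emph{Case 2: $G(3)=3\mathrm{Nn}$, and $\Gamma_3$ contains $C_3^2$ modulo $3$.} Now $G_2/\Gamma_2$ has exponent dividing 2, so $N\mid96$. Lemma \ref{noncyclic} gives $G_2=K$. Then $\delta\geq1/6$, so $x$ is not isolated.

\emph{Case 3: $G(3)=3\mathrm{Nn}$, and $\Gamma_3\subseteq\{\pm I\}$ modulo $3$.} Let $\phi:G_2\to G(3)/\Gamma_3$ be the resulting surjection. Its target is semidihedral of order 16 or dihedral of order 8.

We first show that $\ord_3(j)<0$. Since $\sqrt{-3}$ is ramified at 3, inertia at 3 acts nontrivially on $E[2^\infty]$ modulo $\pm I$. If the reduction were potentially good, inertia would act through a cyclic group of order 4. The reduction would then be supersingular. Since $G(3)$ is a 2-group, there would be no canonical subgroup, so points of order 3 would have valuation $1/8$. Modulo $\pm I$, inertia would then have order 4 on $E[3]$ but order 2 on $E[2^\infty]$, which is absurd. So $n=-\ord_3(j)>0$, and $\phi(u^n)$ is a reflection for some transvection $u$.

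Next we show that $\Gamma(32)\subseteq\ker\phi$. If $t_2\not\sim\pm1,\pm2$, this follows from Lemma \ref{six}. So we may assume $n$ is even. Suppose the normal subgroup $\phi(\Gamma(16))$ has exponent at least 4. Its commutators are fourth powers, so it must be cyclic and lie in the image of $C_3$. We obtain a surjection
\[
\alpha:\Gamma(16)/\Gamma(64)\cong\mathfrak{sl}_2(\Z/4\Z)\to\Z/4\Z
\]
which is negated under conjugation by $u^n$. With $\nu=\operatorname{ad}(u-I)$, this says that $\alpha\equiv\frac n2\,\alpha\circ\nu\pmod2$. As $\nu$ is nilpotent, we get $\alpha\equiv0\pmod2$, a contradiction.

Hence $N\mid96$, and $G_2=K$ by Lemma \ref{noncyclic}. So $\delta\geq1/24$. Since $\delta<1/12$, the group $\Gamma_3$ is trivial mod 3. Thus $\phi$ maps $K$ onto $3\mathrm{Nn}$, and $\phi(-I)=-I$.

Let $K^1=K\cap\SL_2(\Z_2)$. Its elliptic elements map to elements of order 4, which lie in $Q_8$. The character $\det\circ\phi$ of $K^1$ is nontrivial on $u^n$. So it corresponds to the geometric cover $w=s^2$, and the parabolic generators at both cusps map outside $Q_8$. The cusps are rational, so these generators are conjugate to their inverses. Elements of order 8 in $3\mathrm{Nn}$ are not, so the generators map to reflections. Therefore $\Gamma(4m)\subseteq\Gamma_2$. If $m\leq2$, then $N=24$ and $\deg(x)\geq192/24=8$. But $X_1(24)$ has genus 5.

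Finally, suppose $m\geq4$. The normal subgroup $\phi(K^1)$ contains a reflection, so it is $3\mathrm{Ns}$ or $3\mathrm{Nn}$. In the first case the real quadratic field $\Q(\sqrt{r^2-r+1})$ would be $\Q(\sqrt2)$. This is impossible, as $\ord_2(r^2-r+1)$ is even. So the subgroup $H\subseteq K^1$ corresponding to the $s$-line maps onto $Q_8$.

A reflection interchanges two of the quadratic characters of $Q_8$. Hence $H/\{\pm I\}$ has a quadratic character whose set of elliptic branch points is not stable under $s\mapsto-s$. View this set as an element of $\F_2[\sigma]/(\sigma-1)^{2m}$, where $\sigma$ rotates the $2m$ elliptic points. It is not killed by $\sigma^m-1=(\sigma-1)^m$. So its translates span a space of dimension greater than $m\geq4$, contradicting Lemma \ref{gens}. \qed

\end{document}
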